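\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Up}{\operatorname{Up}}
\newcommand{\Bru}{\operatorname{Bru}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\chop}{\operatorname{chop}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

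\begin{document}

\title{Locally convex curves and the symplectic leaves\\
of the Gelfand--Dickey bracket}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the symplectic leaves of the second Gelfand--Dickey bracket on periodic differential operators of arbitrary order $N$. Equivalently, we classify quasiperiodic locally convex curves up to isomonodromic deformation. For $N\ge3$ each conjugacy class of the universal cover of $\GL_N^+$ is the monodromy of one or two leaves. The second leaf consists of operators which are disconjugate on every open period. A Jordan form carries such a leaf, and then only one, precisely when the transposed Jordan partition is orthogonal at each positive eigenvalue and symplectic at each negative one. As an application, we describe the analogue in all orders of the first stability zone of Hill's equation.
\end{abstract}

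\section{Introduction}
\label{sect:intro}

Fix $N\ge1$ and let $\cD_N$ be the affine space of differential operators
\[ L=\partial^N+u_1\partial^{N-1}+\cdots+u_N \]
with smooth, real, $1$-periodic coefficients. A basis of solutions with positive Wronskian is a curve $\gamma:\RR\to\RR^N$ with $\det(\gamma,\gamma',\ldots,\gamma^{(N-1)})>0$, that is, a \emph{locally convex} (or \emph{nondegenerate}) curve. It satisfies $\gamma(t+1)=g\gamma(t)$ for some $g\in\GL_N^+$. The matrix $g$ is the \emph{monodromy} of $L$, and its eigenvalues are the \emph{multipliers}. We call two matrices \emph{similar} if they are conjugate in $\GL_N=\GL(N,\RR)$.

A \emph{leaf} is a path component of the set of operators whose monodromy is similar to a given matrix. Ovsienko and Khesin \cite{OK} proved that these are the symplectic leaves of the second Gelfand--Dickey bracket. This theorem is our only contact with Poisson geometry. Conjugation by a positive periodic function makes $u_1$ constant, so the leaves with $\det g=1$ correspond to those of the classical $W_N$-algebra, where $u_1=0$.

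For $N=2$ the leaves of the $W_N$-algebra are the coadjoint orbits of the Virasoro group, classified in \cite{Kuiper, LP, Kirillov, Segal}. The case $N=3$ was treated by Khesin and B.~Shapiro \cite{KS1,KS2}; see also \cite{BN}. For scalar monodromy the answer is due to Little \cite{Little} when $N=3$ and to M.~Shapiro \cite{Shapiro} in general. To our knowledge, the classification for arbitrary monodromy has remained open for every $N\ge4$. We carry it out here.

The Frenet frame of $\gamma$ is a curve in $\SO_N$. Lifting it to $\Spin_N$ selects a preimage $\tilde g$ of $g$ in the universal cover $\widetilde{\GL}{}_N^+$. The conjugacy class of this \emph{lifted monodromy} is constant on a leaf. There is one further invariant. Call $L$ \emph{convex} if no nonzero solution has zeros of total multiplicity at least $N$ at two points $s<t<s+1$. This is the same as disconjugacy on each open interval of length $1$ \cite{Coppel}. We say that a leaf, and each operator in it, is \emph{exceptional} if all operators in the leaf are convex.

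\begin{theo}
\label{theo:ordinary}
Let $N\ge3$. Each conjugacy class of $\widetilde{\GL}{}_N^+$ is the lifted monodromy of exactly one leaf which is not exceptional.
\end{theo}

This follows quickly from known results on locally convex curves with fixed initial and final frames \cite{Little, Shapiro, Anisov, SS, GS2}. Those results do not determine the exceptional leaves. Along a leaf, the relative position of the two frames ranges over a conjugacy class, which meets many Bruhat cells, and convexity may be lost on passing from one cell to another.

Given a real eigenvalue $\mu$ of $g$, let $\lambda_1(\mu)\ge\lambda_2(\mu)\ge\cdots$ be the sizes of its Jordan blocks, followed by zeros. We call $g$ \emph{admissible} if, modulo $2$,
\begin{align*}
\lambda_1(\mu)\equiv\lambda_2(\mu),\quad \lambda_3(\mu)\equiv\lambda_4(\mu),\quad\ldots &\qquad\text{for every eigenvalue }\mu<0,\\
\lambda_2(\mu)\equiv\lambda_3(\mu),\quad \lambda_4(\mu)\equiv\lambda_5(\mu),\quad\ldots &\qquad\text{for every eigenvalue }\mu>0.
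\end{align*}
Nothing is required of the non-real eigenvalues. Our main result is the following.

\begin{theo}
\label{theo:main}
Let $N\ge1$ and $g\in\GL_N^+$. If $g$ is admissible, there is exactly one exceptional leaf with monodromy similar to $g$. Otherwise there is none.
\end{theo}

Set $\epsilon_+(g)=1$ if $g$ has a Jordan block of odd size with positive eigenvalue, and $\epsilon_+(g)=0$ otherwise. Define $\epsilon_-(g)$ in the same way, using negative eigenvalues.

\begin{coro}
\label{coro:count}
Let $N\ge3$. Two operators lie on the same leaf if and only if their lifted monodromies are conjugate and either both or neither are exceptional. The number of leaves with monodromy similar to $g\in\GL_N^+$ is
\[ 2^{\,2-\epsilon_+(g)-\epsilon_-(g)}+
\begin{cases}1,& g\text{ admissible},\\ 0,&\text{otherwise.}\end{cases} \]
\end{coro}

Call a matrix \emph{quadratic} if it is similar to a direct sum of copies of one block
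\begin{equation}
\label{eq:quadratic}
\begin{pmatrix}\tau&-\rho\\1&\tau\end{pmatrix},\qquad \rho\ge0,\quad \tau^2+\rho>0.
\end{equation}
Call it \emph{elementary} if it is scalar or quadratic. The proof of Theorem \ref{theo:main} also shows how exceptional operators are built.

\begin{theo}
\label{theo:factor}
The exceptional operators form a closed subset of $\cD_N$. A composition of exceptional operators is exceptional. Every exceptional operator is a composition of exceptional operators with elementary monodromy.
\end{theo}

Exceptional leaves fill a set with nonempty interior. The next result describes a region of $\cD_N$ which, for Hill's equation, extends from the non-oscillatory operators to the end of the first stability zone.

\begin{theo}
\label{theo:zone}
Let $\cS_N$ be the connected component of $\partial^N$ in the set of operators in $\cD_N$ with no negative multiplier. Then $\cS_N$ is the union of the leaves of the constant coefficient operators whose characteristic roots have imaginary part in $(-\pi,\pi)$. Every $L\in\cS_N$ is exceptional, has cyclic monodromy, and is a composition of periodic operators of orders $1$ and $2$. The multipliers, counted with multiplicity, separate the leaves in $\cS_N$.
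\end{theo}

Section \ref{sect:arcs} collects the facts we need about convex arcs, most of them drawn from the study of the Bruhat stratification of $\Spin_N$ by Goulart and Saldanha \cite{GS}. Section \ref{sect:curves} introduces quasiperiodic curves and proves Theorem \ref{theo:ordinary}. Elementary monodromies are handled in Section \ref{sect:elementary}. In Section \ref{sect:invariant} we show that an exceptional curve splits along certain invariant subspaces. Section \ref{sect:jordan} provides enough such subspaces to prove Theorems \ref{theo:main} and \ref{theo:factor}. Theorem \ref{theo:zone} is proved in Section \ref{sect:zone}, and Section \ref{sect:final} lists some questions.

\section{Convex arcs}
\label{sect:arcs}

Let $\Up^+\subset\GL_N$ be the group of upper triangular matrices with positive diagonal and $\Up^1$ its unipotent subgroup. We identify $\Orth_N=\GL_N/\Up^+$ with the space of oriented complete flags and write $h\cdot x$ for the action of $\GL_N$. The $j$-dimensional subspace of the flag $x$ is $x_j$. Flags $x,y$ are \emph{transverse} if $x_j\cap y_{N-j}=0$ for all $j$. The \emph{Bruhat cell} $\Bru_P$ is the $\Up^+$-orbit of the signed permutation matrix $P$. The open cells are those made of flags transverse to $I$, and $\Up^1$ acts simply transitively on each of them.

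Let $\cH$ be the convex cone of matrices $\Lambda$ with $\Lambda_{j+1,j}>0$ and $\Lambda_{ij}=0$ for $i>j+1$. An absolutely continuous curve $\Gamma$ in $\Orth_N$ is \emph{locally convex} if $G^{-1}G'\in\cH$ almost everywhere for one, and hence every, absolutely continuous lift $G$ to $\GL_N$. This condition is invariant under $\GL_N$. An \emph{arc} is a locally convex curve on a compact interval, by default $[0,1]$. We topologize arcs by $(\Gamma(0),\Gamma^{-1}\Gamma')\in\Orth_N\times L^1$; the second coordinate ranges over a convex set.

For a permutation $\sigma\in S_N$, we use the elements $\acute\sigma$, $\grave\sigma$ and $\hat\sigma=\acute\sigma\grave\sigma^{-1}$ of $\Spin_N$ defined in \cite{GS}, and the same symbols for their images in $\SO_N$. Recall that $\acute\sigma$ and $\grave\sigma$ come from a reduced word for $\sigma$ on replacing each transposition by the rotation through $\pi/2$ or $-\pi/2$, respectively. The longest permutation is $\eta$. We need the following results of \cite{GS}, where $N=n+1$; they are immediate for $N\le2$.

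\begin{enumerate}[label=(B\arabic*)]
\item The times at which a locally convex curve fails to be transverse to a fixed flag are isolated. A lifted curve leaving $1\in\Spin_N$ enters $\Bru_{\acute\eta}$, and a curve arriving from $\Bru_{\acute\eta}$ ends in $\Bru_{\hat\eta\grave\sigma}$ for some $\sigma$ (Theorem 3).
\item If a locally convex curve stays transverse to a fixed flag, any two of its points are transverse (Lemmas 4.1 and 5.3). This applies in particular to curves of small diameter.
\item In $\SO_N$ we have $\hat\sigma=\diag((-1)^{i+\sigma(i)})$ and $\acute\eta e_i=(-1)^{i-1}e_{N+1-i}$ (Lemma 3.3). There is an arc from $I$ through $\acute\eta$ to $\hat\eta=(-1)^{N-1}I$ whose interior lies in $\Bru_{\acute\eta}$ (Lemma 6.1).
\end{enumerate}

The next lemma is a form of \cite[Theorem 1]{GS1}.

\begin{lemma}
\label{lemma:stable}
Let $\Gamma^m\to\Gamma$ be locally convex curves converging locally uniformly on an open interval, and let $F^m\to F$ be flags. If each $\Gamma^m$ stays transverse to $F^m$, then $\Gamma$ stays transverse to $F$.
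\end{lemma}

\begin{proof}
We may assume $F^m=F=I$. Suppose $\Gamma(t_0)$ is not transverse to $I$. After applying an upper triangular matrix, $\Gamma(t_0)$ is represented by a boundary point of the set $\Pos_\eta$ of totally positive lower unitriangular matrices \cite[Lemma 6.3]{GS}. By \cite[Lemma 5.7]{GS}, for small $\epsilon>0$ the point $\Gamma(t_0+\epsilon)$ lies in $\Pos_\eta$ and $\Gamma(t_0-\epsilon)$ lies outside its closure. The same holds for $\Gamma^m$ with $m$ large. Thus $\Gamma^m$ meets $\partial\Pos_\eta$, no point of which is transverse to $I$.
\end{proof}

An arc is \emph{convex} if its flags at any two distinct interior times are transverse. It is \emph{strictly convex} if, in addition, its endpoints are transverse.

\begin{lemma}
\label{lemma:convex}
\begin{enumerate}[label=(\alph*)]
\item An arc is convex if and only if some flag is transverse to all its interior points. In this case each endpoint is such a flag.
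\item Convexity is a closed condition and strict convexity is an open one.
\item A convex arc starting at $I$ ends in $\Bru_{\hat\eta\grave\sigma}$ for some $\sigma\in S_N$.
\item Strictly convex arcs from $I$ to $x$ exist if and only if $x\in\Bru_{\acute\eta}$, and they form a path connected set.
\end{enumerate}
\end{lemma}

\begin{proof}
One implication in (a) is (B2). If $\Gamma$ is convex, it is transverse to $\Gamma(s)$ on $(s,1)$; let $s\to0$ and apply Lemma \ref{lemma:stable}. The other endpoint is similar.

Closedness in (b) follows from (a) and Lemma \ref{lemma:stable}. Strict convexity means transversality to $\Gamma(0)$ on $(0,1]$. For nearby arcs this persists on a short interval $(0,\epsilon]$ by (B2), and on $[\epsilon,1]$ by compactness.

Item (c) and the first claim of (d) follow from (a), (B1), (B3) and the action of $\Up^1$. Given two strictly convex arcs from $I$ to $x$, shrink both to short initial subarcs and interpolate their logarithmic derivatives linearly. This is a path of strictly convex arcs starting at $I$. Apply to each the element of $\Up^1$ which brings its endpoint back to $x$.
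\end{proof}

\begin{fact}[\cite{Little, Shapiro, Anisov, SS, GS2}]
\label{fact:nonconvex}
Let $N\ge3$ and $z\in\Spin_N$. There are non-convex arcs whose lift goes from $1$ to $z$. If $z$ lies in an open Bruhat cell, they form a path connected set.
\end{fact}

To read this off the references, recall from \cite{SS} that the homotopy type of the space of arcs from $1$ to $z$ depends only on $\chop(z)$, the open cell from which arcs arrive at $z$. By \cite[Section 8]{GS2}, this space has two components if that cell is $\Bru_{\acute\eta}$ and one otherwise. In the first case the convex arcs form one component, by Lemma \ref{lemma:convex}. The regularity class of the arcs is immaterial, as in Lemma \ref{lemma:smooth} below.

Suppose $h\in\GL_N$ fixes $\Gamma(t_0)$. To \emph{bend} $\Gamma$ at $t_0$ by $h$ is to replace $\Gamma(t)$ by $h\cdot\Gamma(t)$ for $t\ge t_0$. The result is again an arc, and it depends continuously on $\Gamma$, $t_0$ and $h$.

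\begin{lemma}
\label{lemma:bend}
Let $\Gamma$ be an arc and $t_0\in(0,1)$. Let $v$ be a nonzero vector and $\phi$ a nonzero covector with $v\in\Gamma(t_0)_j\subseteq\ker\phi$ for some $j$. Then $T_c=I+c\,v\otimes\phi$ fixes $\Gamma(t_0)$ for all $c\in\RR$. For any interval around $t_0$ there is a value of $c$ such that bending at $t_0$ by $T_c$ makes $\Gamma$ non-convex on that interval.
\end{lemma}

\begin{proof}
The first claim is clear. Let $\gamma(t)$ span $\Gamma(t)_1$ and let $\nu(s)$ be a covector with kernel $\Gamma(s)_{N-1}$. By (B1) we can choose $s<t_0<t$ inside the interval with $\nu(s)(v)\ne0$ and $\phi(\gamma(t))\ne0$. Then
\[ \nu(s)(T_c\gamma(t))=\nu(s)(\gamma(t))+c\,\nu(s)(v)\,\phi(\gamma(t)) \]
vanishes for some $c$, so that $\Gamma(s)$ and $T_c\cdot\Gamma(t)$ are not transverse.
\end{proof}

\section{Quasiperiodic curves}
\label{sect:curves}

Let $\cP$ be the space of pairs $(\Gamma,g)$, where $\Gamma$ is an arc and $g\in\GL_N$. Let $\cQ\subset\cP$ be defined by $\Gamma(1)=g\cdot\Gamma(0)$, which forces $\det g>0$. We extend each $\xi=(\Gamma,g)\in\cQ$ to $\RR$ by $\Gamma(t+1)=g\cdot\Gamma(t)$ and call it a \emph{quasiperiodic curve} with monodromy $g$. For $A\subseteq\GL_N$, let $\cQ(A)$ be the set of curves with monodromy in $A$. The group $\GL_N$ acts by $h(\Gamma,g)=(h\cdot\Gamma,hgh^{-1})$.

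Two curves are \emph{equivalent} if one can be deformed to a linear image of the other through curves with similar monodromies. A path in a similarity class has the form $h_sgh_s^{-1}$, so such a deformation can always be taken inside a single $\cQ(g)$. Shifting the parameter preserves the equivalence class. A curve is \emph{convex} if its arcs on all intervals $[a,a+1]$ are convex, and \emph{exceptional} if all equivalent curves are convex. To prove that a class is exceptional it thus suffices to test the arcs on $[0,1]$.

\begin{lemma}
\label{lemma:retract}
A neighborhood of $\cQ$ in $\cP$ retracts onto $\cQ$ by a map which preserves $g$ and $\Gamma(0)$.
\end{lemma}

\begin{proof}
Using a partition of unity, choose $t_0\in(0,1)$ depending continuously on $\Gamma$ such that $\Gamma([t_0,1])$ has small diameter. By (B2), $\Gamma(t_0)$ and $\Gamma(1)$ are transverse. If $g\cdot\Gamma(0)$ is close to $\Gamma(1)$, there is a unique unipotent $h$ fixing $\Gamma(t_0)$ with $h\cdot\Gamma(1)=g\cdot\Gamma(0)$. Bend at $t_0$ by $h$.
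\end{proof}

The retraction has three consequences which we use repeatedly.

\begin{enumerate}[label=(R\arabic*)]
\item Let $(\Gamma^s,g^s)$, $s\in[0,1]$, be a path in $\cQ$. Any small perturbation of the path $(\Gamma^s(0),g^s)$ is realized by a nearby path in $\cQ$, unchanged for those $s$ where the perturbation vanishes. Indeed, rotate the arcs and retract.
\item Two curves close enough to a given $\xi\in\cQ$, and with the same monodromy $g'$, are joined by a path in $\cQ(g')$. Indeed, join the arcs by a short path and retract. In particular, the path components of $\cQ(g)$ are open and closed.
\item If $\xi_0$ and $\xi_1$ are equivalent, every curve close enough to $\xi_0$ is equivalent to a curve in any prescribed neighborhood of $\xi_1$. This combines (R1) and (R2).
\end{enumerate}

\begin{lemma}
\label{lemma:closed}
The exceptional curves form a closed subset of $\cQ$.
\end{lemma}

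\begin{proof}
Let $\xi_0$ be a limit of exceptional curves. By (R3), every curve equivalent to $\xi_0$ is a limit of convex curves, and is therefore convex.
\end{proof}

A \emph{frame} of $(\Gamma,g)\in\cQ$ is an absolutely continuous lift $G:\RR\to\GL_N$ of $\Gamma$ with $G(t+1)=gG(t)$. Frames form a convex set. One frame can be chosen continuously: write $g\Gamma(0)=\Gamma(1)U$ with $U\in\Up^+$ and put $G(t)=\Gamma(t)((1-t)I+tU)$ on $[0,1]$. The logarithmic derivative $\Lambda=G^{-1}G'$ is $1$-periodic. Conversely, $G(0)$ and a periodic integrable $\Lambda$ with values in $\cH$ determine a quasiperiodic curve, with $g=G(1)G(0)^{-1}$. For an operator, the Wronskian matrix of a basis of solutions is a frame of a quasiperiodic curve. This curve is convex exactly when the operator is.

\begin{lemma}
\label{lemma:smooth}
This construction is a bijection from leaves of $\cD_N$ to equivalence classes in $\cQ$. Exceptional leaves correspond to exceptional classes.
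\end{lemma}

\begin{proof}
If $\Lambda$ is smooth, the entries of $Ge_1$ are a basis of solutions of a unique operator in $\cD_N$, with the same curve of flags. It therefore suffices to approximate a path in $\cQ(g)$ by a path with smooth frames, keeping those endpoints which are already smooth.

Convolve each $\Lambda$ with a positive kernel, letting its width tend to zero at smooth endpoints, near which we take the path to be constant. The values stay in $\cH$, and the monodromy changes slightly. We restore it by adding to $\Lambda$ a small smooth periodic upper triangular function $b$. The resulting first variation of the monodromy is $\bigl(\int_0^1GbG^{-1}dt\bigr)g$. This map is onto, since the Lie algebras of the stabilizers of two transverse flags span all matrices. By compactness a finite dimensional space of functions $b$ serves for the whole path, and the implicit function theorem gives the correction. The last claim follows from this approximation and the closedness of convexity.
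\end{proof}

From now on equivalence classes in $\cQ$ are also called leaves.

\begin{proof}[Proof of Theorem \ref{theo:ordinary}]
We use curves in $\SO_N$ and fix $\tilde g$. Let $X$ be the set of curves with lifted monodromy $\tilde g$ which are non-convex on $[0,\frac12]$. Reparametrizing a non-convex curve, we see that every non-exceptional leaf with this lifted monodromy meets $X$.

Consider the restriction map from $X$ to the connected space of arcs $[\frac12,1]\to\SO_N$. Its fibers are sets of non-convex arcs with prescribed endpoints in $\Spin_N$. By Fact \ref{fact:nonconvex} the map is onto. It is open, since the endpoints of the first half can be adjusted by a small rotation and a small bend. Its fiber is connected whenever $g^{-1}\cdot\Gamma(1)$ is transverse to $\Gamma(\frac12)$, a dense condition by (B1).

If $X$ were the union of two disjoint nonempty open sets, their images would overlap in a nonempty open set, over which all fibers would be disconnected. So $X$ is connected, and by (R2) it lies in one leaf.
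\end{proof}

\section{Elementary monodromies}
\label{sect:elementary}

For $g\in\GL_N$, let $\ex(g)$ be the number of exceptional leaves with monodromy similar to $g$. The scalar case is known \cite{Shapiro, Anisov}; we include a short proof.

\begin{prop}
\label{prop:scalar}
We have $\ex(\mu I)=1$ if $(-1)^{N-1}\mu>0$, and $\ex(\mu I)=0$ otherwise.
\end{prop}

\begin{proof}
We may normalize all curves by $\Gamma(0)=I$, so that $\Gamma(1)=\operatorname{sign}(\mu)I$. By Lemma \ref{lemma:convex}(c), convexity requires $\Gamma(1)=\hat\eta$, which is the stated sign condition. Assume it holds. Convex arcs exist by (B3). By Lemma \ref{lemma:convex}(a), an arc from $I$ to $\hat\eta$ is convex if and only if both its halves are strictly convex. Convexity is therefore open as well as closed. Finally, the convex arcs form a path connected set: move the midpoint to $\acute\eta$ by $\Up^1$, and apply Lemma \ref{lemma:convex}(d) to each half.
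\end{proof}

Now let $g$ be quadratic, as in Equation \ref{eq:quadratic}. Then $N$ is even and $g=\tau I+J$ with $J^2=-\rho I$.

\begin{lemma}
\label{lemma:normal}
Let $x$ be an oriented flag. Assume that $\rho>0$ or that $x$ is transverse to $g\cdot x$. Then $x$ is represented by a basis $(v_1,\ldots,v_N)$ such that
\[ Jv_i=\varepsilon_iv_{\sigma(i)},\qquad Jv_{\sigma(i)}=-\rho\,\varepsilon_iv_i\qquad (i<\sigma(i)), \]
for an involution $\sigma$ without fixed points and signs $\varepsilon_i$. In this basis $x=I$ and $g\cdot x\in\Bru_P$, where $Pe_i=\varepsilon_ie_{\sigma(i)}$ and $Pe_{\sigma(i)}=-\varepsilon_ie_i$. In particular, $P^2=-I$.
\end{lemma}

\begin{proof}
Let $v_1$ be a positive generator of $x_1$. Either hypothesis gives $Jv_1\notin x_1$, so $Jv_1\in x_m\smallsetminus x_{m-1}$ for some $m>1$. Set $\sigma(1)=m$ and $v_m=\pm Jv_1$, with the sign given by the orientation.

Choose a covector $\nu$ vanishing on $x_{m-1}$ but not on $Jv_1$. Then $V'=\ker\nu\cap\ker\nu J$ is a $J$-invariant complement to the plane $\langle v_1,v_m\rangle$. Each $x_j$ is the sum of its intersections with these two subspaces, and the flag induced on $V'$ satisfies the same hypothesis. The basis is obtained by induction.

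On the plane $\langle v_i,v_{\sigma(i)}\rangle$ the matrix of $g$ has positive determinant and lower left entry $\varepsilon_i$. Hence $g\in\Up^+P\Up^+$.
\end{proof}

\begin{prop}
\label{prop:quadratic}
If $g$ is quadratic, then $\ex(g)=1$. The exceptional leaf contains every curve in $\cQ(g)$ which is strictly convex on $[0,1]$.
\end{prop}

\begin{proof}
For a curve which is strictly convex on $[0,1]$, apply Lemma \ref{lemma:normal} to $x=\Gamma(0)$. By Lemma \ref{lemma:convex}(d) we get $P=\acute\eta$, that is, $\sigma=\eta$ and $\varepsilon_i=(-1)^{i-1}$. This determines the matrix of $g$ in the new basis. Conversely, these choices do give $P=\acute\eta$, because $N$ is even. Lemma \ref{lemma:convex}(d) now shows that such curves exist and lie in a single leaf $E$.

The flags $x$ transverse to $g\cdot x$ form a nonempty Zariski open set, which is dense. By (R1), every leaf contains a curve starting at such a flag. Thus $E$ is the only leaf which can be exceptional.

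Assume $\rho>0$. Let $Y$ be the set of flags $x$ which are joined to $g\cdot x$ by a convex arc but are not transverse to $g\cdot x$. We claim that $Y$ lies in a semialgebraic set of codimension at least $2$. For $x\in Y$, Lemmas \ref{lemma:normal} and \ref{lemma:convex}(c) give $P=-\grave\sigma$ with $\sigma\ne\eta$. As $\sigma$ is an involution, $\grave\sigma^{-1}=\acute\sigma$, whence $\hat\sigma=P^{-2}=-I$. By (B3), $i+\sigma(i)$ is odd for all $i$. Let $j$ be the least index with $\sigma(j)\ne N+1-j$. Parity excludes $\sigma(j)=N-j$, so $j<\sigma(j)\le N-j-1$. Therefore
\[ x_j\cap Jx_j=0,\qquad x_{N-j-1}\cap Jx_j\ne0. \]
For fixed $x_j$, this asks the subspace $x_{N-j-1}/x_j$, of codimension $j+1$ in $\RR^N/x_j$, to meet a fixed subspace of dimension $j$. That condition has codimension $2$, which proves the claim.

Consider a path $(\Gamma^s,g)$ in $\cQ(g)$ with $\Gamma^0$ strictly convex on $[0,1]$. By the claim and (R1), an arbitrarily small perturbation, fixing $\Gamma^0$, makes $\Gamma^s(0)$ avoid $Y$. Along the perturbed path every convex arc is strictly convex. By Lemma \ref{lemma:convex}(b), all its arcs are convex. Letting the perturbation tend to zero, we find that $\Gamma^1$ is convex on $[0,1]$. So $E$ is exceptional.

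If $\rho=0$, then $g$ is a limit of quadratic matrices with $\rho>0$. By (R1) and the openness of strict convexity, a curve of $E$ is a limit of exceptional curves. Lemma \ref{lemma:closed} completes the proof.
\end{proof}

\section{Invariant subspaces}
\label{sect:invariant}

Let $V=\RR^N$ and let $W$ be a $g$-invariant subspace of dimension $d$, $0<d<N$. Write $g_W$ and $g_{V/W}$ for the induced maps. Let $A=A(g,W)$ be the affine space of matrices which preserve $W$ and induce these same two maps.

A curve $\xi=(\Gamma,g')\in\cQ(A)$ is \emph{transverse to $W$} if $\Gamma(t)_{N-d}\cap W=0$ for all $t$. It then has two \emph{factors}, given by the flags
\[ (\Gamma(t)_j+W)/W\ \text{ in }V/W,\qquad \Gamma(t)_{N-d+j}\cap W\ \text{ in }W. \]
To see that these are locally convex, let $W$ be spanned by the last $d$ basis vectors and choose quasiperiodic lifts $G_1,G_2$ of the two curves of flags. Lifting the columns of $G_1$ to $\Gamma(t)_{N-d}$ gives a frame $G$ of $\xi$. Its logarithmic derivative is block triangular and lies in $\cH$, so
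\begin{equation}
\label{eq:block}
G=\begin{pmatrix}G_1&0\\ *&G_2\end{pmatrix},\qquad
G^{-1}G'=\begin{pmatrix}G_1^{-1}G_1'&0\\ \beta K&G_2^{-1}G_2'\end{pmatrix}.
\end{equation}
Here $\beta$ is a positive periodic function, and the only nonzero entry of $K$ is a $1$ in the upper right corner. Thus the factors belong to $\cQ(g_{V/W})$ and $\cQ(g_W)$.

Conversely, any two factors, any $\beta$ and any lower left block of $G(0)$ determine, through Equation \ref{eq:block}, a curve in $\cQ(A)$ transverse to $W$. The last two data range over a convex set. Since frames can be chosen continuously, we obtain the following.

\begin{lemma}
\label{lemma:assemble}
Every element of $\cQ(g_{V/W})\times\cQ(g_W)$ is the pair of factors of a curve in $\cQ(A)$. If the pairs of factors of two curves are joined by a path, the curves are joined by a path in $\cQ(A)$.
\end{lemma}

For an operator $L$, the covectors vanishing on $W$ give a translation invariant space of solutions. Transversality says that its Wronskian has no zero. This holds exactly when the space is the kernel of some $L_1\in\cD_{N-d}$. In that case $L=L_2L_1$ with $L_2\in\cD_d$, and the factors are the curves of $L_1$ and $L_2$.

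\begin{lemma}
\label{lemma:limit}
A curve with convex factors is convex. If curves $\xi^m\to\xi$ are transverse to invariant subspaces $W^m\to W$ and have convex factors, then $\xi$ is transverse to $W$.
\end{lemma}

\begin{proof}
Fix $a\in\RR$. The flags of the two factors at time $a$ combine into a complete flag $F$ with $F_d=W$. If the factors are convex, the curve is transverse to $F$ on $(a,a+1)$. The first claim follows from Lemma \ref{lemma:convex}(a). For the second, pass to a subsequence along which the flags $F^m$ converge, apply Lemma \ref{lemma:stable}, and let $a$ vary.
\end{proof}

\begin{lemma}
\label{lemma:induce}
The curves in $\cQ(g)$ which are transverse to $W$ and have exceptional factors form a union of path components of $\cQ(g)$. They are all exceptional.
\end{lemma}

\begin{proof}
Transversality is an open condition, and the factors depend continuously on a transverse curve. By (R2), applied to the factors, our set is open. It is closed by Lemmas \ref{lemma:limit} and \ref{lemma:closed}. Its elements are convex by Lemma \ref{lemma:limit}.
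\end{proof}

The converse fails for a general $W$: the closed convex curve of $\partial(\partial^2+4\pi^2)$ has a non-convex factor. Let $C$ be the similarity class of $g$. We say that $W$ is \emph{good} if the following two conditions hold:
\begin{itemize}
\item $A\cap C$ is dense in $A$;
\item every path in $A$ is a uniform limit of paths in $C$ which share with it those of its endpoints that lie in $C$.
\end{itemize}
The approximating paths need not lie in $A$.

\begin{prop}
\label{prop:split}
Let $W$ be good. Every exceptional curve in $\cQ(g)$ is transverse to $W$ and has exceptional factors. If $\ex(g_W)\le1$ and $\ex(g_{V/W})\le1$, then
\[ \ex(g)=\ex(g_W)\,\ex(g_{V/W}). \]
\end{prop}

\begin{proof}
Let $\xi\in\cQ(g)$ be exceptional and let $Z$ be its path component in $\cQ(A)$. By goodness and (R1), every curve in $Z$ is a limit of curves equivalent to $\xi$, and is therefore convex. For the same reason, a curve in $Z$ with monodromy in $C$ is equivalent to $\xi$. Note that $Z$ is invariant under shifts of the parameter.

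\emph{Every $(\Gamma,g')\in Z$ is transverse to $W$.} Otherwise, after a shift, there are $t_0\in(0,1)$ and a nonzero $v\in\Gamma(t_0)_{N-d}\cap W$. Choose $\phi\ne0$ vanishing on $\Gamma(t_0)_{N-d}+W$, and bend at $t_0$ by $T_c=I+c\,v\otimes\phi$. The new arc defines a curve with monodromy $T_cg'$. This matrix lies in $A$, since $T_c$ induces the identity on $W$ and on $V/W$. So the bent curves belong to $Z$ for all $c$. By Lemma \ref{lemma:bend} one of them is not convex, a contradiction.

\emph{Every $(\Gamma,g')\in Z$ has convex factors.} Suppose the factor in $W$ is not convex. After a shift, it has non-transverse flags $y,y'$ at times $0<t_0<t_1<1$. For some $j$ there are a nonzero $v\in y_j\cap y'_{d-j}$ and a nonzero covector on $W$ vanishing on $y_j+y'_{d-j}$. For $i=0,1$, extend this covector to a covector $\phi_i$ on $V$ vanishing on $\Gamma(t_i)_{N-d}$. Then $T^i_c=I+c\,v\otimes\phi_i$ is as in Lemma \ref{lemma:bend} at time $t_i$. Consider the arc given by
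\[ \Gamma\ \text{ on }[0,t_0],\qquad T^0_c\cdot\Gamma\ \text{ on }[t_0,t_1],\qquad T^0_cT^1_{-c}\cdot\Gamma\ \text{ on }[t_1,1]. \]
The product $T^0_cT^1_{-c}$ induces the identity on $W$ and on $V/W$. So this arc, with monodromy $T^0_cT^1_{-c}g'$, belongs to $Z$ for all $c$. Again Lemma \ref{lemma:bend} gives a contradiction. For the factor in $V/W$, choose a vector and a covector of $V/W$ in the same way. Pull the covector back to a covector $\phi$ on $V$, lift the vector to $v_i\in\Gamma(t_i)_{N-d}$, and use $T^i_c=I+c\,v_i\otimes\phi$.

By Lemma \ref{lemma:assemble}, any deformation of the factors of $\xi$ with fixed monodromies ends at the factors of a curve in $Z$. These are convex. Hence the factors of $\xi$ are exceptional.

It remains to prove that $\ex(g)=1$ when $\ex(g_W)=\ex(g_{V/W})=1$. Assemble two exceptional factors into a curve in $\cQ(A)$, and use (R1) to move its monodromy slightly into $A\cap C$. The factors remain exceptional by (R2). By Lemma \ref{lemma:induce}, $\ex(g)\ge1$.

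Finally, let $\xi,\xi'\in\cQ(g)$ be exceptional. Their factors are exceptional, hence equivalent. So there is a block diagonal matrix $h$, with blocks commuting with $g_{V/W}$ and $g_W$, such that the factors of $h\xi'$ are joined by paths to those of $\xi$. By Lemma \ref{lemma:assemble}, $h\xi'\in Z$. Its monodromy lies in $C$, so it is equivalent to $\xi$.
\end{proof}

\section{Jordan forms}
\label{sect:jordan}

We now show that every matrix which is not elementary has a good subspace. The density of $A\cap C$ says that $C$ is an induced class in the sense of Lusztig and Spaltenstein \cite{LS}. Over the real numbers $A\cap C$ may be disconnected, and we need a way around the separating walls. The next lemma provides it. It is a real version of a computation of Kraft and Procesi \cite{KP}.

\begin{lemma}
\label{lemma:branch}
Let $r\ge3$ and let $X_0$ be nilpotent, with $d-1$ Jordan blocks of size $r$, one of size $r-1$ and one of size $1$. Let $O$ be the class of nilpotent matrices with $d$ blocks of size $r$. If two elements of $O$ are conjugate under $\GL^+$ and close enough to $X_0$, they are joined by a path in $O$ inside any prescribed neighborhood of $X_0$.
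\end{lemma}

\begin{proof}
Take a Jordan basis of $X_0$. Let $v_1,\ldots,v_{d-1}$ generate the blocks of size $r$, and let $\phi_i$ be the covector dual to $X_0^{r-1}v_i$. For $X\in O$ near $X_0$, the span of the vectors $X^jv_i$ and the common kernel of the covectors $\phi_iX^j$ are complementary and depend continuously on $X$. They are $X$-invariant, since $X^r=0$. After conjugation by a matrix close to $I$, we may therefore assume that $X$ agrees with $X_0$ on the first $d-1$ blocks and preserves the sum of the last two.

Let $e,f$ generate the last two blocks of $X_0$. Then $e,Xe,\ldots,X^{r-2}e,f$ is a basis of their sum. Write $Xf=af+k(X)e$ with $\deg k\le r-2$, and divide: $k(x)=(x-a)k_1(x)+b$. After replacing $f$ by the nearby vector $f-k_1(X)e$, we have
\[ Xf=af+be,\qquad p(X)e=cf, \]
where $a,b,c$ are small and $p$ is monic of degree $r-1$. The characteristic polynomial on this subspace is $(x-a)p(x)-bc$. It equals $x^r$ if and only if
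\[ bc=-a^r,\qquad p(x)=(x^r-a^r)/(x-a). \]
Given these equations, there is a single Jordan block on the subspace if and only if $(a,b,c)\ne0$.

So every element of $O$ near $X_0$ is conjugate, by a matrix near $I$, to a member of a family in $O$ parametrized by the punctured surface $bc=-a^r$. For odd $r$, the coordinates $(b,c)$ identify this surface with a punctured plane, and we are done. For even $r$, it is the disjoint union of two punctured planes, distinguished by the sign of $b-c$, with coordinates $(a,b+c)$. They are exchanged by $f\mapsto-f$, which reverses orientation. As all blocks of $X$ have even size, its centralizer lies in $\GL^+$. The two pieces therefore lie in different $\GL^+$-classes.
\end{proof}

Suppose the minimal polynomial of $g$ is $q^r$, with $q$ irreducible over $\RR$. Set $K_j=\ker q(g)^j$ and $d_j=\dim K_j/K_{j-1}$, so that $d_1\ge\cdots\ge d_r>0$. For $q=x-\mu$, the partition $(d_j)$ is the transpose of $(\lambda_i(\mu))$.

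\begin{lemma}
\label{lemma:good}
A proper nonzero subspace $W$ is good in each of the following cases:
\begin{enumerate}
\item $W$ is a sum of primary components of $g$;
\item the minimal polynomial is $q^r$, $W=K_j$, and either $\deg q=2$ or $d_j>d_{j+1}$;
\item the minimal polynomial is $(x-\mu)^r$, $r\ge3$, $d_1=\cdots=d_r$ and $W=K_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case 1 we have $A\subseteq C$. In the other cases write $W=K_j$. Each $g'\in A$ preserves all the $K_i$, and $q(g')$ induces maps
\[ B_i:K_{i+1}/K_i\to K_i/K_{i-1}. \]
For $i\ne j$ the map $B_i$ is independent of $g'$ and injective. If $B_j$ is injective, then $\ker q(g')^i=K_i$ for all $i$. If it is not, $\ker q(g')^j$ is larger than $K_j$. Thus $g'\in C$ if and only if $B_j$ is injective.

The map $g'\mapsto B_j$ is affine. For $\deg q=1$ its image is the space of all linear maps. For $\deg q=2$ the quotients are complex vector spaces on which $g$ acts as a scalar $\mu$, and the image is the space of all complex linear maps. Indeed, adding a complex linear block $B$ to $g'$ adds $(\mu-\bar\mu)B$ to $B_j$. In case 2 it follows that $A\smallsetminus C$ is an algebraic set of codimension at least $2$, so $W$ is good.

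In case 3 set $d=d_1$ and $X=g'-\mu I$. Now $A\smallsetminus C$ is the irreducible hypersurface $\det B_2=0$. On it, the Jordan type of Lemma \ref{lemma:branch} is characterized by the Zariski open conditions $\rank X^{r-1}\ge d-1$ and $\rank X^{r-2}\ge2d-1$. This type does occur: in one Jordan chain $v_r\mapsto\cdots\mapsto v_1$ of $g-\mu I$, send $v_3$ to $v_1$ instead of $v_2$. The other types therefore have codimension at least $2$ in $A$. So any path in $A$ can be approximated by one which leaves $C$ only at finitely many interior times, at matrices of this type.

All elements of $A\cap C$ are conjugate under $\GL^+$. To see this, let $v$ be a $d$-tuple of vectors generating the Jordan blocks of $g$. Then $(X^{r-1}v,\ldots,Xv,v)$ is a Jordan basis for $g'$, and its determinant is a fixed multiple of $(\det B_2)^2$. By Lemma \ref{lemma:branch}, each passage through $A\smallsetminus C$ can be replaced by a short detour in $C$.
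\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We prove by induction on $N$ that, for every $g\in\GL_N$, $\ex(g)$ is $1$ if $g$ is admissible and $0$ otherwise. The integer $d$ occurs $\lambda_d(\mu)-\lambda_{d+1}(\mu)$ times in the transposed partition of a real eigenvalue $\mu$. Thus admissibility means that $d$ occurs an even number of times whenever $(-1)^d\mu>0$.

If no case of Lemma \ref{lemma:good} applies, then $g$ is elementary. Quadratic matrices are admissible, and $\mu I$ is admissible if and only if $(-1)^{N-1}\mu>0$. Here the claim is given by Propositions \ref{prop:scalar} and \ref{prop:quadratic}.

Otherwise take $W$ as in Lemma \ref{lemma:good}. The parts of the transposed partitions of $g$ are shared between $g_W$ and $g_{V/W}$. In cases 1 and 2, equal parts belonging to a real eigenvalue stay together. In case 3, $g_W$ receives two equal parts. So $g$ is admissible if and only if both $g_W$ and $g_{V/W}$ are. Proposition \ref{prop:split} completes the induction.
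\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:factor}]
The first two claims are Lemmas \ref{lemma:closed} and \ref{lemma:induce}. The third follows by induction on $N$ from Lemma \ref{lemma:good} and Proposition \ref{prop:split}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:count}]
By Theorems \ref{theo:ordinary} and \ref{theo:main}, we need only count the conjugacy classes of $\widetilde{\GL}{}_N^+$ over the similarity class of $g$. Write $V=V_-\oplus V_+$, where $V_-$ collects the generalized eigenspaces of the negative eigenvalues and $V_+$ the others. An element of the centralizer of $g$ can have negative determinant on $V_\pm$ if and only if $\epsilon_\pm(g)=1$. Hence the similarity class splits into two $\GL_N^+$-classes if $\epsilon_+=\epsilon_-=0$, and is a single class otherwise.

Let $h\in\GL_N^+$ commute with $g$. The commutator of their lifts is $\pm1$ and is unchanged by deformations of the commuting pair. Deform $g$, through invertible polynomials in $g$, to the map acting as $\pm I$ on $V_\pm$. Then deform $h$ to a diagonal matrix with entries $\pm1$ and at most one entry $-1$ in each of $V_\pm$. In $\Spin_N$ the lifts anticommute exactly when $h$ reverses the orientation of both $V_-$ and $V_+$. So the two lifts of $g$ are conjugate if and only if $\epsilon_+=\epsilon_-=1$, and the formula follows.
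\end{proof}

\begin{example}
For $g=I$ and $N\ge3$ we find three leaves for odd $N$ and two for even $N$, in agreement with \cite{Little, Shapiro}. The matrices $\diag(-1,-2,1)$, $\diag(1,1,2)$ and $\diag(1,2,3)$ carry one, two and three leaves, respectively. For $N\ge4$, a matrix without real eigenvalues carries five.

Convexity of a single operator does not decide its leaf. The operator $\partial^3+\theta^2\partial$, $\theta\ge0$, is convex for $\theta\le2\pi$. By Proposition \ref{prop:split}, it is not exceptional for $\pi<\theta<2\pi$. It is exceptional for $\theta\le\pi$ and for $\theta=2\pi$.
\end{example}

\section{The first stability zone}
\label{sect:zone}

Let $\cS$ be the set of exceptional curves, in any dimension, whose monodromy is cyclic and has no negative eigenvalue.

\begin{lemma}
\label{lemma:cyclic}
Let $\xi=(\Gamma,g)$ be transverse to a minimal nonzero invariant subspace $W$. If both factors belong to $\cS$, so does $\xi$.
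\end{lemma}

\begin{proof}
By Lemma \ref{lemma:induce}, we need only show that $g$ is cyclic. Suppose it is not. A lift of a cyclic vector of $V/W$ then generates an invariant complement $V'$ to $W$, and $V'$ contains an invariant subspace $W'$ isomorphic to $W$. Let $d=\dim W$. By (B1) there is a time $t$ with $\Gamma(t)_{N-d}\cap W'=0$. Counting dimensions, $\Gamma(t)_{N-d}$ contains a vector $w+w'$ with $0\ne w\in W$ and $w'\in W'$.

Let $\Theta$ be the endomorphism commuting with $g$ which vanishes on $V'$ and sends $w$ to $w'$. Then $\Theta^2=0$, and $(I-s\Theta)\xi$, $s\in[0,1]$, is a path in $\cQ(g)$. Its endpoint is not transverse to $W$, because $(I-\Theta)(w+w')=w$. This contradicts Lemma \ref{lemma:induce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:zone}]
Let $g$ be cyclic with no negative eigenvalue. Let $L_g$ be the constant coefficient operator whose characteristic roots are the principal logarithms of the eigenvalues of $g$. Its monodromy is similar to $g$. It is a composition of operators $\partial-a$ and $(\partial-a)^2+\theta^2$ with $0<\theta<\pi$. These are exceptional by Section \ref{sect:elementary}, and hence so is $L_g$. By Theorem \ref{theo:main}, $\cS$ is the union of the leaves of the operators $L_g$. By Lemma \ref{lemma:induce}, the factorization persists along each leaf.

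In dimension $N$ this union is connected and contains $\partial^N$. It remains to show that $\cS$ is open and closed among curves with no negative multiplier.

Let $\xi\in\cS$ have monodromy $g$. By (R3), a curve near $\xi$ is equivalent to a curve $(\Gamma',g')$ near a curve of $L_g$. The operator $L_{g'}$ has a nearby curve as well. The two monodromies are cyclic with equal characteristic polynomials, so they are conjugate by a matrix close to $I$. By (R2) the two curves are equivalent. Thus $\cS$ is open.

Now let $\xi^m\to\xi$, where $\xi^m\in\cS$ and $\xi$ has no negative multiplier. By Lemma \ref{lemma:closed}, $\xi$ is exceptional. We prove $\xi\in\cS$ by induction on $N$. For $N\le2$ this follows from Proposition \ref{prop:scalar}. Let $N\ge3$. As $\cS$ is open, we may assume that each $\xi^m$ has simple multipliers. A minimal invariant subspace $W^m$ is then good, so $\xi^m$ is transverse to it with factors in $\cS$. Along a subsequence, $W^m\to W$. By Lemma \ref{lemma:limit}, $\xi$ is transverse to $W$. Its factors are limits of those of $\xi^m$, and lie in $\cS$ by induction.

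If $W$ is minimal, Lemma \ref{lemma:cyclic} gives $\xi\in\cS$. Otherwise $\dim W=2$, and the factor in $W$ lies on the leaf of a composition of two first order operators. It is therefore transverse to an invariant line $W_1\subset W$, and so is $\xi$. Apply Lemma \ref{lemma:cyclic} first to $W/W_1\subset V/W_1$ and then to $W_1\subset V$.
\end{proof}

\section{Final remarks}
\label{sect:final}

Admissibility says that the transposed partition of a positive multiplier is the Jordan type of a nilpotent element of an orthogonal Lie algebra, and that of a negative multiplier is the Jordan type of one in a symplectic Lie algebra. In our proof this comes out of the parity in Proposition \ref{prop:scalar} and the pairing in Proposition \ref{prop:quadratic}. We have no conceptual explanation. One would be useful for classifying the leaves of the Drinfeld--Sokolov brackets of other split Lie algebras, which we have not attempted.

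We have also said nothing about the topology of an individual leaf. For scalar monodromy this is the question of the homotopy type of spaces of locally convex curves with fixed frames, studied in \cite{Saldanha, SS, GS2, AGS}. For other monodromies it requires an understanding of how those spaces fit together over the intersections of a conjugacy class with the Bruhat cells.

\end{document}
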